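\documentclass[12pt]{amsart}
\usepackage{fullpage,amsthm,amsmath,amssymb,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thm*}{Theorem}

\title{The Two-Phase Problem for Harmonic Measure in Arbitrary Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-phase problem for harmonic measure with no geometric assumption on the domains. If the logarithm of the Radon--Nikodym derivative is $C^{k,\alpha}$ with $k+\alpha\ge1/2$, then the free boundary is a $C^{k+1,\alpha}$ hypersurface outside a closed set of locally finite $(n-2)$-dimensional Minkowski content. For $n\ge3$ the threshold $1/2$ is sharp: below it, in an example with poles at infinity, the singular set contains a hyperplane.
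\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega^+,\Omega^-\subset\R^n$, $n\geq 2$, be disjoint domains with harmonic measures $\omega^\pm$. The poles may be finite or at infinity (see Section \ref{sec:defs}). Suppose that, in an open set $U$,
$$\omega^-=h\,\omega^+,\qquad \log h\in C^{k,\alpha},\qquad k\ge0,\ \alpha\in(0,1).$$
Let $\Sigma$ be the common support of $\omega^\pm$ in $U$. It agrees with $\partial\Omega^\pm\cap U$ up to a polar set, and exactly if the domains are Wiener regular. How regular is $\Sigma$ when nothing else is assumed?

The problem goes back to Kenig and Toro \cite{KT}, who treated $\log h\in\mathrm{VMO}$ in 2-sided non-tangentially accessible (NTA) domains. Engelstein \cite{E} proved that the boundary of a 2-sided NTA domain with $\log h\in C^{k,\alpha}$ is $C^{k+1,\alpha}$ if $n=2$, or if the domain is Lipschitz or sufficiently Reifenberg flat. Badger, Engelstein and Toro \cite{BET1,BET2} removed the flatness assumption. They showed that the singular set has dimension at most $n-3$, that blowups are unique, and that the singular set lies in countably many $C^{1,\beta}$ manifolds for $\beta<\alpha/2$. McCurdy \cite{Mc} then bounded its Minkowski content. All of these results require both domains to be NTA. For arbitrary domains, Azzam, Mourgoglou, Tolsa and Volberg \cite{AMTV} proved that mutual absolute continuity implies rectifiability outside a set of harmonic measure zero (see also \cite{AM}). Their theorem does not control the size of that set.

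Our main theorem removes the NTA condition.

\begin{thm}\label{main}
Let $\Omega^\pm\subset\R^n$ be disjoint domains with $\log h\in C^{k,\alpha}$. Assume one of the following:
\begin{itemize}
\item[(a)] $k+\alpha\ge1/2$;
\item[(b)] $n=2$ and both poles are finite;
\item[(c)] $\Sigma$ is porous (for instance, one of the two domains satisfies the corkscrew condition).
\end{itemize}
Then $\Sigma$ is locally the graph of a $C^{k+1,\alpha}$ function outside a relatively closed set $\cS$. When $n=2$, $\cS$ is empty. When $n\ge3$, $\cS$ has locally finite $(n-2)$-dimensional upper Minkowski content. If $\log h$ is $C^\infty$ or analytic, then so is $\Sigma\setminus\cS$.
\end{thm}

Without the NTA condition the dimension $n-2$ is attained, even with $h\equiv1$ (Remark \ref{sharpdim}). One would like to drop (a)--(c) altogether. Our second theorem shows that this is impossible, and that the exponent in (a) is optimal.

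\begin{thm}\label{example}
For every $n\ge3$ there are disjoint domains $\Omega^\pm\subset\R^n$ with a common boundary, and with poles at infinity, such that:
\begin{itemize}
\item $\omega^-=h\omega^+$ on the whole boundary, and $\log h$ is bounded with modulus of continuity $Cr^{1/2}\log(1/r)$. In particular $\log h\in C^{0,\alpha}$ for all $\alpha<1/2$.
\item The boundary contains a hyperplane, and is not a topological hypersurface near any point of that hyperplane.
\end{itemize}
\end{thm}

In this example $\Omega^+\cup\Omega^-$ omits a half-space. We do not know an example with finite poles, or one in which $\Omega^-$ is the exterior of $\Omega^+$. We also leave open the planar case with a pole at infinity when (a) and (c) both fail.

The only obstruction to regularity is infinite order vanishing of the Green's functions $u^\pm$. Split $\Sigma=\cR\cup\cS\cup\cZ$ according to whether they vanish to first order, to finite higher order, or to infinite order. The next theorem holds for every exponent. Given it, Theorem \ref{main} says that $\cZ=\emptyset$.

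\begin{thm}\label{structure}
Let $\Omega^\pm\subset\R^n$ be disjoint domains with $\log h\in C^{k,\alpha}$.
\begin{enumerate}
\item At each $Q\in\cR\cup\cS$ there is a nonzero homogeneous harmonic polynomial $P^Q$, of some degree $d\geq1$, with
$$h(Q)u^+(x)-u^-(x)=P^Q(x-Q)+O(|x-Q|^{d+\alpha}).$$
\item $\cR$ is open and dense in $\Sigma$, has full harmonic measure in $\Sigma$, and is locally the graph of a $C^{k+1,\alpha}$ function ($C^\infty$ or analytic if $\log h$ is).
\item $\cS$ lies in countably many $C^{1,\alpha}$ manifolds of dimension at most $n-2$. It is empty if $n=2$.
\item $\cZ$ is closed in $U$. If $K\subset U\setminus\cZ$ is compact and $0<\varepsilon<1$, then $\cS\cap K$ can be covered by $C_K\varepsilon^{2-n}$ balls of radius $\varepsilon$.
\end{enumerate}
\end{thm}

The exponent in (3) is new even for NTA domains. Proposition \ref{strata} answers the question, raised in \cite[Remark 1.3]{BET2}, of whether one can take $\beta=\alpha$.

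Several ideas come from the theory of nodal sets. Expansions as in (1), and their use for singular sets, go back to Bers \cite{Bers} and Han \cite{Han}. Kim, Lee and Shahgholian \cite{KLS} and Kim \cite{Kim} obtained them, at points of finite order, for equations whose conductivity jumps across the nodal set. Our covering argument follows the strategy of Naber and Valtorta \cite{NV}, which Huang and Jiang \cite{HJ} extended to H\"older coefficients under a doubling assumption. The exponent $1/2$ also appears in Liu's recent unique continuation theorem for the linear equation $\operatorname{div}(\gamma\nabla u)=0$ with scalar $\gamma$ \cite{Liu}. We use the same regularization scale as Liu, and a weight of the same type. Raising the frequency step by step is the scheme of the counterexamples of Pli\'s \cite{Plis}, Miller \cite{Miller} and Meshkov \cite{Mesh}. Those constructions glue explicit solutions by changing the coefficients on open sets. Here $u^\pm$ must be exactly harmonic in connected sets, so such a gluing is not available.

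The approach is as follows. The function $h(Q)u^+-u^-$, introduced in \cite{E}, is close to a harmonic function by an estimate that uses only the positivity of $\omega^+$ (Section \ref{sec:approx}). This replaces both NTA theory and the monotonicity formulae, and gives Theorem \ref{structure} in Sections \ref{sec:blowups}--\ref{sec:size} (the planar claim in (3) is Proposition \ref{plane}). Section \ref{sec:nondeg} shows that $\cZ=\emptyset$ in cases (a)--(c). Section \ref{sec:example} constructs the example, using an exact controllability argument to cancel the gluing errors.

\section{Notation and Definitions}\label{sec:defs}

If the pole of $\Omega^\pm$ is finite, $u^\pm$ is the Green's function, extended by zero and then made upper semicontinuous. Away from the pole it is subharmonic with $\Delta u^\pm=\omega^\pm$, and it vanishes outside $\Omega^\pm$ except on a polar set. A pole at infinity means that $u^\pm$ is a positive harmonic function in $\Omega^\pm$ that vanishes continuously on the boundary. We then extend it by zero and set $\omega^\pm=\Delta u^\pm$. The set $U$ contains no pole. In all cases
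\begin{equation}\label{problem}
u^\pm\ge0\text{ are subharmonic in }U,\qquad u^+u^-=0\text{ a.e.},\qquad \Delta u^-=h\,\Delta u^+ .
\end{equation}
As in \cite{E}, we regard $h$ as a function on $U$ with $\log h\in C^{k,\alpha}_{\rm loc}(U)$. Put
$$u=u^+-u^-,\qquad v^Q=h(Q)u^+-u^-,\qquad M(Q,r)=\sup_{B(Q,r)}|u| .$$
Throughout, $K$ is a compact subset of $U$. Constants may depend on $n$, $\alpha$, $K$, and the bounds for $h$ and $u$ near $K$.

\begin{defin}
The {\bf order} of $Q\in\Sigma$ is $d(Q)=\sup\{m: M(Q,r)=O(r^m)\text{ as }r\downarrow0\}$. We set $\cR=\{d=1\}$, $\cS=\{1<d<\infty\}$ and $\cZ=\{d=\infty\}$.
\end{defin}

\begin{defin}
$\Sigma$ is {\bf porous} if for each $K$ there is $c>0$ such that every ball $B(Q,r)$ with $Q\in\Sigma\cap K$ and $r<c$ contains a ball of radius $cr$ disjoint from $\Sigma$.
\end{defin}

\section{$u$ is almost harmonic}\label{sec:approx}

\begin{lem}\label{approx}
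Let $B$ be a ball with $\overline B\subset U$ and let $a>0$. Let $H$ and $H^+$ be the Poisson integrals in $B$ of $au^+-u^-$ and $u^+$. Then
$$|au^+-u^--H|\le \Big(\sup_B|h-a|\Big)H^+\quad\text{in }B.$$
\end{lem}

\begin{proof}
If $G_B$ is the Green's function of $B$, the Riesz decomposition gives
$$H^+-u^+=\int G_B(\cdot,y)\,d\omega^+(y),\qquad H-(au^+-u^-)=\int G_B(\cdot,y)(a-h(y))\,d\omega^+(y).$$
The claim follows since $G_B$, $\omega^+$ and $u^+$ are nonnegative.
\end{proof}

\begin{cor}\label{continuity}
The functions $u^\pm$ are continuous in $U$, and $\Sigma=U\cap\partial\{u^+>0\}=U\cap\partial\{u^->0\}$. In particular $u=0$ on $\Sigma$, and the sign of $u$ is locally constant in $U\setminus\Sigma$.
\end{cor}

\begin{proof}
Let $w=hu^+-u^-$. By Lemma \ref{approx}, $w$ is within $Cr^\alpha$ of a bounded harmonic function in $B(x,r)$. So its oscillation in $B(x,r^{3/2})$ is at most $C(r^{1/2}+r^\alpha)$, and $w$ is continuous. We have $u^+=\max(w,0)/h$ and $u^-=\max(-w,0)$ almost everywhere. These identities hold everywhere, because a subharmonic function is the limit of its averages.

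Near a point where $u^+>0$ we have $u^-=0$, hence $\omega^-=\omega^+=0$. The same holds with the signs reversed. Thus $\Sigma\subset\partial\{u^\pm>0\}$. Conversely, by the minimum principle, $u^\pm$ is not harmonic near a point of $\partial\{u^\pm>0\}$.
\end{proof}

Near a point of $(\partial\Omega^\pm\cap U)\setminus\Sigma$ the function $u^\pm$ is harmonic and positive, so the complement of $\Omega^\pm$ is polar there. This justifies the description of $\Sigma$ in the introduction.

Fix $Q\in\Sigma\cap K$. Define $y_r\in L^2(\mathbb S^{n-1})$ by $y_r(\xi)=v^Q(Q+r\xi)$, and write $\|\cdot\|$ for the $L^2$ norm on the sphere. Since $|v^Q|=h(Q)u^++u^-$ is subharmonic,
\begin{equation}\label{supL2}
0<M(Q,r/2)\le C\|y_r\|\le CM(Q,r).
\end{equation}
Let $\pi_j$ be the projection onto spherical harmonics of degree $j$, let $\pi_{\le d}=\sum_{j\le d}\pi_j$ (and so on), and let $\Lambda=\sum_j2^{-j}\pi_j$. If $H_r$ is the Poisson integral of $v^Q$ in $B(Q,r)$, Lemma \ref{approx} gives
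\begin{equation}\label{step}
\sup_{B(Q,r/2)}|v^Q-H_r|\le Cr^\alpha\|y_r\|,\qquad \|y_{r/2}-\Lambda y_r\|\le Cr^\alpha\|y_r\|.
\end{equation}
Note that no doubling property is needed for these estimates.

\section{Blowups at points of finite order}\label{sec:blowups}

For an integer $d\ge0$ set
$$A_d(Q,r)=\|\pi_{>d}y_r\|/\|\pi_{\le d}y_r\|\in[0,\infty].$$

\begin{lem}\label{cone}
Given $d\geq0$ and $\eta\in(0,1]$ there is $r_0>0$ with the following property. If $Q\in\Sigma\cap K$, $r\le r_0$ and $A_d(Q,r)\le1/\eta$, then
$$A_d(Q,r/2)\le\tfrac34\max\{\eta,A_d(Q,r)\}\qquad\text{and}\qquad\liminf_{s\downarrow0}s^{-d}M(Q,s)>0 .$$
\end{lem}

\begin{proof}
By \eqref{step}, with $C$ depending on $d$ and $\eta$,
\begin{align*}
\|\pi_{\le d}y_{r/2}\|&\ge2^{-d}(1-Cr^\alpha)\|\pi_{\le d}y_r\|,\\
\|\pi_{>d}y_{r/2}\|&\le2^{-d}\big(\tfrac12A_d(Q,r)+Cr^\alpha\big)\|\pi_{\le d}y_r\|.
\end{align*}
This gives the first claim, so the hypothesis persists at all scales $2^{-j}r$. The second claim follows by iterating the first inequality, since $\sum_j(2^{-j}r)^\alpha<\infty$.
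\end{proof}

\begin{prop}\label{expansion}
Let $d\ge1$ and $Q\in\Sigma\cap K$, and suppose $M(Q,r)=o(r^{d-1})$. There are $C$ and $r_0$, depending on $d$ but not on $Q$, such that
\begin{equation}\label{decay}
M(Q,\lambda r)\le C\lambda^dM(Q,r),\qquad 0<\lambda\le1,\ r\le r_0 .
\end{equation}
Moreover there is a homogeneous harmonic polynomial $P$ of degree $d$, possibly zero, with
\begin{equation}\label{taylor}
|v^Q(Q+x)-P(x)|\le C|x|^{d+\alpha},\qquad|x|\le r_0/2 .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{cone}, $A_{d-1}(Q,r)>1$ for all $r\le r_0$. That is, $\|\pi_{<d}y_r\|\le\|\pi_{\ge d}y_r\|$. Put $r_j=2^{-j}r$ and $a_j=r_j^{-d}y_{r_j}$. By \eqref{step},
$$\|a_{j+1}-2^d\Lambda a_j\|\le Cr_j^\alpha\|a_j\|.$$
Hence $\|\pi_{\ge d}a_{j+1}\|\le(1+Cr_j^\alpha)\|\pi_{\ge d}a_j\|$, and $\|a_j\|\le C\|a_0\|$. With \eqref{supL2} this proves \eqref{decay}.

Now take $r=r_0$, so that the errors above are $O(r_j^\alpha)$. The operator $2^d\Lambda$ is the identity in degree $d$, so $\pi_da_j=P+O(r_j^\alpha)$ for some $P$. It contracts higher degrees by at least a factor $2$. As $\alpha<1$, this gives $\pi_{>d}a_j=O(r_j^\alpha)$. Finally $\|\pi_{<d}a_j\|\le\frac12\|\pi_{<d}a_{j+1}\|+Cr_j^\alpha$, and the sequence is bounded, so $\pi_{<d}a_j=O(r_j^\alpha)$. Thus $\|a_j-P\|\le Cr_j^\alpha$, and the first estimate in \eqref{step} yields \eqref{taylor}.
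\end{proof}

Apply the proposition with $d=1,2,\dots$ until $P\ne0$. We find that $d(Q)$ is a positive integer or $\infty$, and we obtain Theorem \ref{structure}(1).

\begin{cor}\label{usc}
If $d=d(Q)<\infty$ and $\eta\in(0,1]$, then for every small $r$ we have $A_d(Q',r)\le\eta$ for all $Q'\in\Sigma$ close enough to $Q$. The order is upper semicontinuous on $\Sigma$. In particular $\cZ$ is closed in $U$ and $\cR$ is open in $\Sigma$.
\end{cor}

\begin{proof}
By \eqref{taylor}, $A_d(Q,r)\to0$ as $r\downarrow0$. For fixed $r$, $y_r$ depends continuously on the center. Lemma \ref{cone} then gives $d(Q')\le d$.
\end{proof}

\section{Optimal H\"older regularity and higher regularity}\label{sec:holder}

\begin{prop}\label{strata}
Let $Q_0\in\Sigma$ have finite order $d$, and let $m$ be the dimension of $\{e:\partial_eP^{Q_0}=0\}$. Near $Q_0$, the points of order $d$ lie in an $m$-dimensional $C^{1,\alpha}$ manifold. If $d\ge2$ then $m\le n-2$.
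\end{prop}

\begin{proof}
Let $K$ be a small closed ball about $Q_0$. By Corollary \ref{usc} the set $E$ of points of order $d$ in $K$ is closed. Let $Q,Q'\in E$ and $\ell=|Q-Q'|$. In $B(Q,\ell)$ we have $|v^Q-v^{Q'}|\le C\ell^\alpha u^+\le C\ell^{d+\alpha}$. So, by \eqref{taylor},
$$|P^Q(x-Q)-P^{Q'}(x-Q')|\le C\ell^{d+\alpha},\qquad x\in B(Q,\ell).$$
Hence the derivatives of order $j\leq d$ of these two polynomials differ by $O(\ell^{d+\alpha-j})$ at $Q$. Whitney's extension theorem \cite[Chapter VI]{Stein} gives $F\in C^{d,\alpha}(\R^n)$ whose Taylor polynomial at each $Q\in E$ is $P^Q(\cdot-Q)$.

The derivatives of $F$ of order $d-1$ are $C^{1,\alpha}$ and vanish on $E$. Their gradients at $Q_0$ span a space of dimension $n-m$. The implicit function theorem gives the manifold. Finally, a harmonic polynomial of degree $d\ge2$ depends on at least two variables.
\end{proof}

For higher regularity we use the hodograph argument of \cite[Section 8]{E}. That argument is local, and proves the following.

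\begin{thm*}[Engelstein]
Let a $C^{1,\alpha}$ hypersurface $\Gamma$ divide a ball into two parts. Let $u^\pm$ be positive harmonic functions in the two parts, vanishing on $\Gamma$, with $|\nabla u^-|=h|\nabla u^+|\ne0$ on $\Gamma$. If $\log h$ is $C^{k,\alpha}$, $C^\infty$ or analytic, then $\Gamma$ is respectively $C^{k+1,\alpha}$, $C^\infty$ or analytic.
\end{thm*}

\begin{proof}[Proof of Theorem \ref{structure}(2)]
Let $Q_0\in\cR$. By Corollary \ref{usc} and Proposition \ref{strata}, in a small cylinder about $Q_0$ the set $\Sigma$ is contained in a $C^{1,\alpha}$ graph. If $\Sigma$ omitted a point of the graph, its complement in the cylinder would be connected. Then $u$ would have a single sign there, contrary to Corollary \ref{continuity}. So $\Sigma$ is the whole graph, and $u$ has opposite signs on the two sides. By Kellogg's theorem $u^\pm$ are $C^{1,\alpha}$ up to the graph, and \eqref{taylor} gives $|\nabla u^-|=h|\nabla u^+|\ne0$ on it. The theorem just quoted applies.

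Next, $\omega^+(B(Q,r))\le Cr^{n-2}M(Q,2r)$. This is $O(r^n)$ at points of $\cS$ and $o(r^n)$ at points of $\cZ$. By Proposition \ref{strata}, $\cS$ has Lebesgue measure zero. Hence $\omega^\pm(\cS\cup\cZ)=0$. As $\Sigma$ is the support of $\omega^\pm$, the set $\cR$ is dense in it.
\end{proof}

\section{The size of the singular set}\label{sec:size}

By Corollary \ref{usc} and compactness, Theorem \ref{structure}(4) follows from the next proposition. A dyadic number is a power of $2$.

\begin{prop}\label{covering}
Given $d_0$ there are $\eta,r_0,C>0$ with the following property. Let $1\le d\le d_0$, let $r\le r_0$ be dyadic, and let $E\subset\cS\cap K$ satisfy $\operatorname{diam}E\le r/8$ and $A_d(Q,r)\le\eta$ for all $Q\in E$. Then, for each $\varepsilon>0$, $E$ can be covered by $C(1+r/\varepsilon)^{n-2}$ balls of radius $\varepsilon$.
\end{prop}

\begin{proof}
We choose $\eta$ small and then $r_0$ small, and we induct on $d$. If $d=1$ then $E=\emptyset$ by Lemma \ref{cone}. Let $d\ge2$ and $\varepsilon\le r$.

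\medskip\noindent{\bf Step 1: stopping scales.}
For $Q\in E$ let $s(Q)$ be the largest dyadic $s\le r$ with $A_{d-1}(Q,s)\le1/\eta$. Put $s(Q)=0$ if there is none. By Lemma \ref{cone} there is $\theta=\theta(\eta)>0$ such that $A_{d-1}(Q,s)\le\eta$ for all dyadic $s\le\theta s(Q)$. After subdividing, the inductive hypothesis gives:
\begin{equation}\label{induct}
\parbox{0.82\textwidth}{a subset of $E$ of diameter at most $\rho$, on which $s(\cdot)\ge\rho/4$, can be covered by $C(1+\rho/\varepsilon)^{n-2}$ balls of radius $\varepsilon$.}
\end{equation}
So we may assume that $E'=\{Q\in E:s(Q)<r\}$ is not empty.

In Steps 2 and 3 the constants do not depend on $\eta$.

\medskip\noindent{\bf Step 2: a single polynomial.}
Let $Q\in E'$ and let $s\in(s(Q),r]$ be dyadic. Then $A_d(Q,s)\le\eta$ and $A_{d-1}(Q,s)>1/\eta$, so $\|y_s-\pi_dy_s\|\le C\eta\|y_s\|$. By \eqref{step}, $s^{-d}\pi_dy_s$ differs from $P_Q:=r^{-d}\pi_dy_r$ by at most $Cr^\alpha\|P_Q\|$. Regard $P_Q$ as a homogeneous harmonic polynomial. Using \eqref{step} again,
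$$|v^Q(x)-P_Q(x-Q)|\le C\eta\|P_Q\|\ell^d\quad\text{in }B(Q,\ell),\qquad s(Q)\le\ell\le r/2.$$
If $Q'\in E'$ as well, we compare the two estimates with $\ell=r/2$ and use $|v^Q-v^{Q'}|\le Cr^\alpha|v^Q|$. The terms of top degree give $\|P_Q-P_{Q'}\|\le C\eta\|P_Q\|$. After multiplying $u$ by a constant, we therefore have one polynomial $P$, with $\|P\|=1$, such that
\begin{equation}\label{oneP}
|v^Q(x)-P(x-Q)|\le C\eta\ell^d\quad\text{in }B(Q,\ell),\qquad Q\in E',\ s(Q)\le\ell\le r/2 .
\end{equation}

\medskip\noindent{\bf Step 3: two cone conditions.}
Let $Q\in E'$ and $Q'\in E$ be distinct, with $\ell=|Q-Q'|\ge s(Q)$. Put $e=(Q'-Q)/\ell$. Since $Q'\in\cS$, \eqref{decay} and \eqref{oneP} give $M(Q',\lambda\ell)\le C\lambda^2\ell^d$. Hence $|P|\le C(\eta+\lambda^2)$ in $B(e,\lambda)$. Taking $\lambda=\sqrt\eta$,
\begin{equation}\label{cone1}
|\nabla P(e)|\le C\sqrt\eta .
\end{equation}
If also $s(Q')\le\ell$, then \eqref{oneP} gives $|P(x-Q)-P(x-Q')|\le C\eta\ell^d$ in $B(Q,\ell)$. The terms of degree $d-1$ yield
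\begin{equation}\label{cone2}
\|\partial_eP\|\le C\eta .
\end{equation}

A harmonic polynomial of two variables, homogeneous and nonzero, has no critical point other than the origin. By compactness there is therefore $\sigma=\sigma(n,d)>0$ with the following property. If $V$ is an $(n-2)$-dimensional subspace and $\|\partial_\nu P\|\le\sigma$ for all unit $\nu\in V$, then every unit vector $e$ with $|\nabla P(e)|\le\sigma$ satisfies $|\pi e|\ge1/2$. Here $\pi$ is the orthogonal projection onto $V$.

\smallskip{\bf Case 1:} such a $V$ exists (this is always so if $n=2$). For small $\eta$, \eqref{cone1} implies $|\pi e|\ge1/2$.

\smallskip{\bf Case 2:} no such $V$ exists. Then the linear map $\nu\mapsto\partial_\nu P$ has at least three singular values larger than $\sigma$. So there is an $(n-3)$-dimensional subspace $V$, with projection $\pi$, such that $\|\partial_\nu P\|\ge\sigma|\nu-\pi\nu|$ for all $\nu$. For small $\eta$, \eqref{cone2} implies $|\pi e|\ge1/2$.

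\medskip\noindent{\bf Step 4: the covering.}
For $x\in E$ let
$$\rho(x)=\varepsilon+\inf_{Q\in E'}\big(s(Q)+|x-Q|\big).$$
This function is 1-Lipschitz, $\varepsilon\le\rho\le2r$, and $s(x)\ge\rho(x)-\varepsilon$. Choose $x_i\in E$, with $\rho_i=\rho(x_i)$, so that the balls $B(x_i,\rho_i/10)$ are disjoint and the balls $B(x_i,\rho_i/2)$ cover $E$. Each set $E\cap B(x_i,\rho_i/2)$ can be covered by $C(\rho_i/\varepsilon)^{n-2}$ balls of radius $\varepsilon$. This is trivial if $\rho_i<4\varepsilon$, and follows from \eqref{induct} otherwise. It remains to show
\begin{equation}\label{packing}
\sum_i\rho_i^{n-2}\le Cr^{n-2}.
\end{equation}
Choose $Q_i\in E'$ with $s(Q_i)+|x_i-Q_i|\le\rho_i$.

In Case 1, either $|x_i-Q_j|\le\rho_j$ or $|x_i-Q_j|\le2|\pi(x_i-Q_j)|$. By symmetry it follows that
$$|x_i-x_j|\le2|\pi(x_i-x_j)|+3\min(\rho_i,\rho_j).$$
Suppose that the balls $B(\pi x_i,\rho_i/10)$ and $B(\pi x_j,\rho_j/10)$ in $V$ meet. The last inequality and the Lipschitz bound on $\rho$ show that $\rho_i$ and $\rho_j$ are comparable and that $|x_i-x_j|\le C\rho_j$. Thus these balls have bounded overlap, which proves \eqref{packing}.

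In Case 2, fix a dyadic $\ell$ and consider the indices with $\ell/2<\rho_i\le\ell$. For two such indices, either $|Q_i-Q_j|\le\ell$ or $|Q_i-Q_j|\le2|\pi(Q_i-Q_j)|$. Hence there are at most $C(r/\ell)^{n-3}$ of them. Summing over $\ell\le2r$ gives \eqref{packing}.
\end{proof}

\begin{rem}\label{sharpdim}
The dimension $n-2$ cannot be lowered. In $\R^3$ put $w=x_1+ix_2$ and $u=\operatorname{Re}\big(w^2(w+i-x_3)\big)$. This function is harmonic and vanishes to second order on the line $w=0$. Its two phases are connected. Indeed, each nodal domain of a horizontal slice reaches one of six sectors at infinity. Let $\beta=\arg(i-x_3)$, which ranges over $(0,\pi)$, and write $w=(i-x_3)\zeta$. The slice is a positive multiple of $\operatorname{Re}\big(e^{3i\beta}(\zeta^3+\zeta^2)\big)$. For $\beta$ near $m\pi/3$, the saddle at $\zeta=-2/3$ joins the sectors with directions $m\pi/3\pm2\pi/3$. The values $m=0,1,2,3$ join all sectors of the same sign. For $n>3$, add dummy variables.
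\end{rem}

\section{Non-degeneracy: $\cZ$ is empty}\label{sec:nondeg}

\subsection{The exponent $1/2$}
We need a classical Carleman inequality (compare \cite{BK}). We include its short proof.

\begin{lem}\label{carleman}
Let $\tau\ge2$ and $\Phi(x)=(e^{|x|}/|x|)^\tau$. For real $f\in C_c^\infty(B(0,1/2)\setminus\{0\})$,
$$\tau^3\int|x|^{-1}\Phi^2f^2\le2\int|x|^2\Phi^2|\Delta f|^2 .$$
\end{lem}

\begin{proof}
Let $t=-\log|x|$, $\psi=\tau(t+e^{-t})$ and $g=e^\psi|x|^{(n-2)/2}f$. Then $e^\psi|x|^{(n+2)/2}\Delta f=(S+A)g$, where
$$S=\partial_t^2+\psi'^2+\Delta_{\mathbb S^{n-1}}-\tfrac{(n-2)^2}4,\qquad A=-2\psi'\partial_t-\psi''.$$
On $\R\times\mathbb S^{n-1}$, $S$ is symmetric and $A$ is antisymmetric. Since $\psi'\ge\tau/2$ on the support of $g$,
$$\|(S+A)g\|_2^2\ge\langle[S,A]g,g\rangle=\int4\psi''g_t^2+(4\psi'^2\psi''-\psi'''')g^2\ge(\tau^3-\tau)\int e^{-t}g^2 .\qedhere$$
\end{proof}

\begin{prop}\label{half}
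If $\log h\in C^{0,1/2}$ then $\cZ=\emptyset$.
\end{prop}

\begin{proof}
Suppose $0\in\cZ$, and let $\eta>0$ be small. After a dilation and a normalization of $u^+$, we may assume that $\overline{B(0,1)}\subset U$, $h(0)=1$ and $|h(x)-h(y)|\le\eta|x-y|^{1/2}$ in $B(0,1)$. Put $w=hu^+-u^-$, so that $|w|$ is comparable to $|u|$. Below, constants do not depend on $\eta$ or $\tau$.

For large $\tau$, cover $B(0,1/2)\setminus\{0\}$ by balls $\frac12B_i$, where $B_i=B(x_i,\delta_i)$, $|x_i|\le1/2$ and $\delta_i=|x_i|/\tau$, in such a way that the balls $20B_i$ have bounded overlap. Let $\varphi_i$ be a partition of unity subordinate to the $B_i$, with $|\nabla^j\varphi_i|\le C_j\delta_i^{-j}$. By Lemma \ref{approx} there are harmonic functions $H_i$ in $4B_i$ with
$$|w-H_i|\le C\eta\delta_i^{1/2}\sup_{4B_i}|u|.$$
Set $f=\sum\varphi_iH_i$. In $B_i\cap B(0,1/2)$ we have $f-H_i=\sum_j\varphi_j(H_j-H_i)$. Interior estimates for $H_j-H_i$ and the subharmonicity of $|u|$ give, in that set,
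$$|f-w|+\delta_i^2|\Delta f|\le C\eta\delta_i^{1/2}\Big(\frac1{|B_i|}\int_{20B_i}w^2\Big)^{1/2}.$$
The weight $\Phi$ varies by a bounded factor on $20B_i$. Summing over $i$,
\begin{equation}\label{errors}
\int_{B(0,1/2)}\Phi^2\big(|x|^{-1}|f-w|^2+\tau^{-3}|x|^2|\Delta f|^2\big)\le C\eta^2\int_{B(0,1)}|x|^{-1}\Phi^2w^2 .
\end{equation}

Since $0\in\cZ$, the integral $I=\int_{B(0,1/4)}|x|^{-1}\Phi^2w^2$ is finite, and $f$ and its derivatives vanish to infinite order at $0$. So Lemma \ref{carleman} applies to $\chi f$, where $\chi\in C_c^\infty(B(0,1/2))$ equals $1$ on $B(0,1/4)$. On the support of $\nabla\chi$ we have $|f|+|\nabla f|\le C\tau\sup|u|$. Also $\Phi$ is decreasing in $|x|<1$. With \eqref{errors} we obtain
$$I\le C\eta^2I+C\,\Phi(1/4)^2\sup_{B(0,1)}u^2 ,$$
where $\Phi(1/4)$ is the value of $\Phi$ on $|x|=1/4$. Fix $\eta$ with $C\eta^2\le1/2$ and let $\tau\to\infty$. Then $w\equiv0$ in $B(0,1/4)$, which contradicts $0\in\Sigma$.
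\end{proof}

\subsection{Blowups at points of infinite order}

\begin{lem}\label{expblowup}
Let $Q\in\cZ$. There are points $x_j\to Q$, scales $\delta_j\to0$ and constants $c_j>0$ such that, after a rotation, $c_jv^Q(x_j+\delta_jx)$ converges locally uniformly to
$$H(x)=e^{x_1}\phi(x_2,\dots,x_n),\qquad\text{where }\Delta\phi+\phi=0\text{ and }\phi\not\equiv0 .$$
\end{lem}

\begin{proof}
Let $x_\tau$ maximize $|v^Q(x)||x-Q|^{-\tau}$ on a fixed small closed ball about $Q$. The maximum exists because $Q\in\cZ$. Since $v^Q$ does not vanish identically near $Q$, $x_\tau\to Q$ as $\tau\to\infty$. Put $\delta_\tau=|x_\tau-Q|/\tau$ and $e_\tau=(x_\tau-Q)/|x_\tau-Q|$. The function $v_\tau(x)=v^Q(x_\tau+\delta_\tau x)/|v^Q(x_\tau)|$ satisfies $|v_\tau(x)|\le|e_\tau+x/\tau|^\tau$.

By Lemma \ref{approx}, on each ball $v_\tau$ is within $o(1)$ of a harmonic function. So a subsequence converges to a harmonic function $H$ with $|H(0)|=1$ and, after a rotation, $|H|\le e^{x_1}$. The bounded function $\phi=e^{-x_1}H$ solves $\Delta\phi+2\partial_1\phi+\phi=0$. Its Fourier transform is therefore supported in $\{\xi_1=0\}$. Being bounded, $\phi$ does not depend on $x_1$.
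\end{proof}

\begin{prop}\label{porous}
If $\Sigma$ is porous then $\cZ=\emptyset$.
\end{prop}

\begin{proof}
Let $H$ and $\phi$ be as in Lemma \ref{expblowup}. The mean of $\phi$ over the sphere of radius $r$ about $x$ is $\phi(x)J(r)$, for a function $J$ that is negative at some $r_1$. If $\phi\ge0$ or $\phi\le0$ on a ball of radius $r_1+1$, then $\phi$ vanishes on the concentric unit ball, and so everywhere. Thus $H$ takes both signs in every ball of radius $r_1+1$.

It follows that the rescalings of $\Sigma$ all meet a fixed ball. By porosity and Corollary \ref{continuity}, $H$ then has a single sign (weakly) on arbitrarily large balls. This is a contradiction.
\end{proof}

\begin{prop}\label{plane}
If $n=2$ then $\cS=\emptyset$. If in addition both poles are finite, then $\cZ=\emptyset$.
\end{prop}

\begin{proof}
Let $Q\in\Sigma$ and $t\ge0$. Suppose that the sets $\Omega^\pm_t=\{x\in\Omega^\pm:\pm v^Q>t\}$ are connected. This holds for $t=0$. With finite poles it holds for all $t$, since by the maximum principle each component contains the pole.

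We claim that there are no polygonal arcs $\gamma^\pm\subset U$ which meet exactly once, cross there, and satisfy
$$\pm v^Q\ge-t\ \text{ on }\gamma^\pm,\qquad\pm v^Q>t\ \text{ at the ends of }\gamma^\pm .$$
Indeed, moving the ends slightly off a polar set, we could close up $\gamma^\pm$ by a path in $\Omega^\pm_t$. That path misses $\gamma^\mp$ and $\Omega^\mp$. We would get two closed curves in the plane that cross exactly once, which is impossible.

If $Q\in\cS$, we may assume $P^Q=\operatorname{Re}z^d$ with $d\ge2$. Let $\gamma^+$ consist of two short segments from $Q$ in the directions $0$ and $2\pi/d$, and let $\gamma^-$ use the directions $\pi/d$ and $3\pi/d$. By \eqref{taylor} these contradict the claim with $t=0$.

If $Q\in\cZ$, then after a translation and a normalization the limit in Lemma \ref{expblowup} is $\operatorname{Re}e^z$. Let $\gamma^+$ have vertices $2,\,0,\,2\pi i,\,2+2\pi i$. Let $\gamma^-$ have vertices $2+\pi i,\,-1+\pi i,\,-1+3\pi i,\,2+3\pi i$. For $\operatorname{Re}e^z$ the inequalities above hold strictly with $t=2$. They therefore hold along the approximating sequence, again contradicting the claim.
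\end{proof}

Propositions \ref{strata} and \ref{plane} complete the proof of Theorem \ref{structure}. Theorem \ref{main} follows from Theorem \ref{structure} and Propositions \ref{half}, \ref{porous} and \ref{plane}.

\section{Degeneracy below the exponent $1/2$}\label{sec:example}

We now prove Theorem \ref{example}. The notation of this section is independent of the previous ones. By adding dummy variables we may assume $n=3$. We work on $\T^2\times\R$, where $\T=\R/2\pi\mathbb Z$, with coordinates $z=(x,y)$ and $t$. We refer to $t$ as time, and identify an interval $J$ with $\T^2\times J$. We will solve
\begin{equation}\label{eq}
\Delta u=f\,\Delta|u| .
\end{equation}
When $|f|<1$ this says that $\Delta u^-=h\Delta u^+$ with $h=(1-f)/(1+f)$.

A small $f$ can turn $e^{-Nt}\cos Nx$ into a slightly higher mode in the variable $y$ (Lemma \ref{raise}). Repeating this sends $N$ to infinity in finite time. The steps fit together only up to tiny errors. These errors excite lower modes, which would eventually dominate, so we cancel them by a further correction of $f$ (Lemma \ref{control}).

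\subsection{Linear estimates}
For a large integer $N$ put
$$T=T(N)=\frac1{\sqrt N\log N},\qquad B=\frac{(\log N)^2}T .$$
Thus $1/N\ll1/B\ll T$. A quantity is {\bf negligible} if it is $O(N^{-m})$ for every $m$. An example is $e^{-cBT}$. Constants $C$ are absolute. Define
$$\|v\|_J=\|e^{Nt}v\|_{L^2(J)},\qquad\|F\|_*=\|(N^2-\Delta)^{-1}(e^{Nt}F)\|_{L^2},\qquad[f]=\sum_{i\le2}N^{-i}\sup|\nabla^if| .$$
By duality,
\begin{equation}\label{mult}
\|fF\|_*\le C[f]\|F\|_*,\qquad\|f\Delta v\|_*\le C[f]\|v\|_J\quad\text{if }\operatorname{supp}f\subset J .
\end{equation}
In the same way, $\|\Delta(fv)-f\Delta v\|_*\le C[f]\|v\|_J$ if $\operatorname{supp}\nabla f\subset J$.

For $\xi\in\mathbb Z^2$ and $F$ supported in a compact interval $I$, define the {\bf moments}
$$m_\xi(F)=\langle F,e^{|\xi|t-i\xi\cdot z}\rangle .$$
Testing against a cutoff of this exponential shows that
\begin{equation}\label{moment}
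|m_\xi(F)|\le N^C\max_{t\in I}e^{(|\xi|-N)t}\,\|F\|_*\qquad\text{if }\big||\xi|-N\big|\le B .
\end{equation}
For $\xi\neq0$ put $e_\xi=e^{-|\xi|t+i\xi\cdot z}/(8\pi^2|\xi|)$.

\begin{lem}\label{green}
There is a real linear operator $G$, commuting with translations and with the reflections in $x$ and $y$, such that $\Delta GF=F$ and the following holds. If $F$ is supported in $I=[t',t'']\subset[-10T,10T]$, then:
\begin{enumerate}
\item $\|GF\|_{[-20T,20T]}\le CNT\|F\|_*$;
\item $\big\|GF-\sum_{N-B<|\xi|<N}m_\xi(F)e_\xi\big\|_{(-\infty,t'-T/20]}$ is a negligible multiple of $\|F\|_*$;
\item $\big\|GF+\sum_{N\le|\xi|<N+B}m_\xi(F)e_\xi\big\|_{[t''+T/20,\infty)}$ is a negligible multiple of $\|F\|_*$.
\end{enumerate}
\end{lem}

\begin{proof}
The operator $\partial_t^2-|\xi|^2$ has the fundamental solutions
$$g^+_\xi=-\frac{e^{-|\xi||t|}}{2|\xi|},\qquad g^-_\xi=-\chi_{\{t<0\}}\frac{\sinh(|\xi|t)}{|\xi|},\qquad\text{with}\quad g^+_\xi-g^-_\xi=-\frac{e^{-|\xi|t}}{2|\xi|}.$$
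(For $\xi=0$, $g^-_\xi=-t\chi_{\{t<0\}}$.) Let $G$ convolve the $\xi$th Fourier coefficient with $g^+_\xi$ if $|\xi|\ge N$, and with $g^-_\xi$ otherwise.

Let $|s-N|\le2B$. If $\pm(|\xi|-s)>0$, the Fourier transform of $e^{st}g^\pm_\xi$ is $((i\sigma-s)^2-|\xi|^2)^{-1}$. Let $F'$ be the part of $F$ with frequencies in a set where $\pm(|\xi|-s)\ge D$, with $0<D\le N$. Plancherel's theorem, and \eqref{mult} applied to a cutoff of $e^{(s-N)t}$, give
$$\|e^{st}(g^\pm*F')\|_{L^2}\le C\frac ND\max_{t\in I}e^{(s-N)t}\,\|F\|_* .$$

For (1), take $s=N-1/T$ when $|\xi|\ge N$ and $s=N+1/T$ when $|\xi|<N$. For (2), take $s=N-B/2$ when $|\xi|\ge N$ or $|\xi|\le N-B$. For the other frequencies replace $g^-$ by $g^+$, which produces the stated sum, and take $s=N-2B$. In both cases we gain a factor $e^{-BT/40}$. For (3), note that $g^-*F$ vanishes to the right of $I$. Replace $g^+$ by $g^-$ when $N\le|\xi|<N+B$, and take $s=N+B/2$ when $|\xi|\ge N+B$.
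\end{proof}

\subsection{Raising the frequency}
Let $\delta>0$ be a small absolute constant, to be fixed below. We always take $N$ large in terms of $\delta$. Let $N'=N+b$ be an integer with $\delta^2\le bT\le2\delta^2$. Write $X=Nx$, $Y=N'y$ and
$$\phi_\theta=\cos\theta\cos X+\sin\theta\cos Y,\qquad W_\theta=\cos\theta\,e^{-Nt}\cos X+\sin\theta\,e^{-N't}\cos Y .$$
The function $W_\theta$ is harmonic. The measure
$$\nu_\theta=(\Delta_{X,Y}+1)|\phi_\theta|=2|\nabla_{X,Y}\phi_\theta|\,\mathcal H^1|_{\{\phi_\theta=0\}}$$
is nonnegative and, as a distribution, depends continuously on $\theta$.

\begin{lem}\label{raise}
If $\delta$ is small, there is an integer $L=L(\delta)\ge5$ such that the following holds for large $N$. Let $\theta\in[0,\pi/2]$ and $\theta'=\theta+\pi/(2L)$. There are $\rho\in[1/2,2]$, a smooth $f$ supported in $(T/3,2T/3)$ with $[f]\le C\delta/(NT)$, and a solution $u$ of \eqref{eq}, such that $\|u\|_{[0,T]}\le C$ and the norms
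$$\|u-W_\theta\|_{[0,T/4]},\qquad\|u-\rho e^{-NT}W_{\theta'}(z,t-T)\|_{[3T/4,T]}$$
are negligible.
\end{lem}

\begin{proof}
Fix $\chi\in C_c^\infty(1/3,2/3)$ with $\int\chi=1$. Let $\phi^\perp=\phi_{\theta+\pi/2}$ and, for $\sigma\in[-1,1]$,
$$f=\frac{\sigma\delta}{NT}\,\chi(t/T)\,\phi^\perp .$$
By \eqref{mult} and Lemma \ref{green}(1), the map $u\mapsto W_\theta+G(f\Delta|u|)$ has Lipschitz constant $C\delta$ in $\|\cdot\|_{[0,T]}$. Its fixed point $u$ depends continuously on $\sigma$ and satisfies $\|u-W_\theta\|_{[0,T]}\le C\delta T^{1/2}$. It is even and $2\pi$-periodic in $X$ and in $Y$.

The only frequencies in $N\mathbb Z\times N'\mathbb Z$ with $||\xi|-N|<B$ are $(\pm N,0)$ and $(0,\pm N')$. So, by Lemma \ref{green}(2) and (3), up to negligible errors $u=W_\theta$ on $[0,T/4]$ and
$$u=c_1e^{-Nt}\cos X+c_2e^{-N't}\cos Y\quad\text{on }[3T/4,T],$$
where
$$c_1=\cos\theta-\frac1{4\pi^2N}\int|u|\,\Delta(fe^{Nt}\cos X),\qquad c_2=\sin\theta-\frac1{4\pi^2N'}\int|u|\,\Delta(fe^{N't}\cos Y).$$
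On $[0,T]$ we have
$$\Delta(fe^{Nt}\cos X)=\frac{\sigma\delta N}Te^{Nt}\Big(\chi(t/T)(\Delta_{X,Y}+1)(\phi^\perp\cos X)+O(\delta^2)\Big),$$
and the same formula holds for $fe^{N't}\cos Y$, with $\cos Y$ in place of $\cos X$ on the right. Also $\||u|-e^{-Nt}|\phi_\theta|\|_{[0,T]}\le C\delta T^{1/2}$. Hence
$$(c_1,c_2)=(\cos\theta,\sin\theta)-\frac{\sigma\delta}{4\pi^2}\int\phi^\perp\,(\cos X,\cos Y)\,d\nu_\theta+O(\delta^2).$$
Since $\phi_\theta=0$ on the support of $\nu_\theta$, the integral equals $q(\theta)(-\sin\theta,\cos\theta)$ with $q(\theta)=\int(\phi^\perp)^2d\nu_\theta$. The functions $\phi_\theta$ and $\phi^\perp$ have only finitely many common zeros, so $q$ is continuous and positive.

The vector $(c_1,c_2e^{-bT})$ therefore has length $1+O(\delta)$ and argument $\theta-\sigma\delta q(\theta)/(4\pi^2)+O(\delta^2)$. Choose $L$ with $\pi/(2L)\le\delta\min q/(8\pi^2)$. By the intermediate value theorem the argument equals $\theta'$ for some $\sigma$.
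\end{proof}

\subsection{Prescribing the moments}
The next lemma uses the usual duality between control and observability (see \cite{Lions}). The point is that the nodal set of $W_\theta$ moves with $t$, in such a way that no growing harmonic function with frequency near $N$ can vanish on it.

\begin{lem}\label{control}
Let $\pi/(2L)\le\theta\le\pi/2-\pi/(2L)$. Let numbers $d_\xi=\overline{d_{-\xi}}$ be given for $||\xi|-N|\le2B$. There is a smooth real function $\gamma$, supported in $|t|\le1/B$ and depending linearly on $(d_\xi)$, such that
$$m_\xi(\gamma\Delta|W_\theta|)=d_\xi\quad\text{for these }\xi,\qquad[\gamma]\le N^C\max|d_\xi| .$$
\end{lem}

\begin{proof}
In this proof $c$ and the implicit constants may depend on $\delta$. Let $\mu_\xi=|\xi|-N$. Let $\chi\ge0$ be smooth, supported in $[-1,1]$, and equal to $1$ on $[-1/2,1/2]$. We look for $\gamma=\chi(Bt)\sum c_\xi e^{\mu_\xi t+i\xi\cdot z}$. The matrix of the resulting linear system is that of the Hermitian form
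$$\mathcal Q=\int\chi(Bt)\Big|\sum c_\xi e^{\mu_\xi t+i\xi\cdot z}\Big|^2e^{Nt}\,d(\Delta|W_\theta|).$$
It suffices to prove $\mathcal Q\ge N^{-C}\sum|c_\xi|^2$; the solution is then unique, and so $\gamma$ is real.

The measure $\Delta|W_\theta|$ is periodic in $X$ and $Y$. Hence different classes of frequencies modulo $N\mathbb Z\times N'\mathbb Z$ are orthogonal for $\mathcal Q$, and we may consider a single class. Since $2N+4B<3N$, its frequencies can be written as $\xi=\kappa+(l_1N,l_2N')$ with $l\in\{-1,0,1\}^2$. Index $c$ and $\mu$ by $l$, with $c_l=0$ for frequencies that do not occur. Assume $\sum|c_l|^2=1$, and put
$$P_t(X,Y)=\sum_lc_le^{\mu_lt}e^{i(l_1X+l_2Y)} .$$
For smooth convex $\beta$ we have $\Delta\beta(W_\theta)=\beta''|\nabla W_\theta|^2\ge N^2\beta''|\nabla_{X,Y}W_\theta|^2$. Letting $\beta$ tend to the absolute value gives $\Delta|W_\theta|\ge N^2(\Delta_{X,Y}+1)|W_\theta|$. Therefore
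$$\mathcal Q\ge cN^2\int_{|t|\le1/(2B)}\int|P_t|^2\,d\nu_{\theta(t)}\,dt,\qquad\text{where }\tan\theta(t)=e^{-bt}\tan\theta .$$

Suppose that a trigonometric polynomial $P$ with spectrum in $\{-1,0,1\}^2$ vanishes on $\{\phi_\vartheta=0\}$, where $0<\vartheta<\pi/2$. For $Y$ near $\pi/2$, $P(\cdot,Y)$ vanishes at the two distinct zeros of $\phi_\vartheta(\cdot,Y)$. So $P=a(Y)\phi_\vartheta$, where $a$ is a trigonometric polynomial, and the degree in $Y$ forces $a$ to be constant. By compactness in $\vartheta$, it follows that
$$\int|P_t|^2\,d\nu_{\theta(t)}\ge c\operatorname{dist}(P_t,\mathbb C\phi_{\theta(t)})^2 ,$$
with the distance taken in $L^2(\T^2)$.

Define $\eta>0$ by $\mathcal Q=N^2\eta^2/B$ (or take $\eta$ arbitrarily small if $\mathcal Q=0$), and suppose that $\eta$ is small. There are two times in $|t|\le1/(2B)$, at least $1/(2B)$ apart, at which the distance above is $O(\eta)$. As $|\mu_lt|\le1$, $P_t$ has norm comparable to $1$. So the four frequencies $l=(\pm1,0),(0,\pm1)$ all occur. At both times their coefficients in $P_t$ are proportional to those in $\phi_{\theta(t)}$, up to factors $1+O(\eta)$. Comparing the two times gives
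$$\mu_{(1,0)}-\mu_{(-1,0)}=O(\eta B),\quad\mu_{(0,1)}-\mu_{(0,-1)}=O(\eta B),\quad\mu_{(0,1)}-\mu_{(1,0)}=-b+O(\eta B).$$
We have $|\kappa+(N,0)|^2-|\kappa-(N,0)|^2=4N\kappa_1$, and similarly for $\kappa_2$. So the first two relations give $\kappa=O(\eta B)$. But then $\mu_{(0,1)}-\mu_{(1,0)}=+b+O(\eta B)$. We conclude that $\eta\ge cb/B\ge c/(\log N)^2$, which proves the lemma.
\end{proof}

\subsection{Gluing}
Take $n_1$ large and set $n_{j+1}=n_j+\lceil\delta^2/T(n_j)\rceil$. The $j$th {\bf stage} consists of $L$ {\bf periods} of length $T(n_j)$. In it we apply Lemma \ref{raise} with $N=n_j$, $N'=n_{j+1}$ and $\theta=0,\frac\pi{2L},\dots,\frac\pi2-\frac\pi{2L}$. We exchange $x$ and $y$ when $j$ is even, so that each stage starts from the mode at which the previous one ends. We omit the very first period. The total time is finite, since
$$\sum_jT(n_j)\le\delta^{-2}\sum_jT(n_j)^2(n_{j+1}-n_j)\le C\delta^{-2}\int_{n_1}^\infty\frac{ds}{s(\log s)^2}.$$

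Number the periods $[t_k,t_{k+1}]$, $k\ge1$, and let $t_*=\lim t_k$. Write $N_k$, $T_k$, $\theta_k$, $\rho_k$ for the parameters of the $k$th period. Set $a_1=1$, $a_{k+1}=\rho_ke^{-N_kT_k}a_k$, and $W_k=a_kW_{\theta_k}(z,t-t_k)$. Call the middle third of each period a {\bf forced interval}. Call $t_k$ a {\bf control time} if $\theta_k\ne0$. Of any two consecutive $t_k$, at least one is a control time.

Let $f_0$ be the sum of the functions $f$ from Lemma \ref{raise}, translated to their periods. Define $u_0=W_1$ for $t\le t_1$. In the $k$th period let $u_0$ equal $W_k$ on the first eighth, $W_{k+1}$ on the last eighth, and $a_k$ times the solution from Lemma \ref{raise} on the middle half. In between, interpolate with smooth cutoffs in $t$.

Let $\|\cdot\|_{k,J}$ and $\|\cdot\|_{k,*}$ be the norms defined above, with $N=N_k$ and $t$ replaced by $t-t_k$, divided by $a_k$. Within ten periods of $t_k$, the norms with indices within ten of $k$ are comparable, with absolute constants. This is because $\rho_k\in[1/2,2]$ and $bT\le2\delta^2$.

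Let $\zeta_k(t)$ be a smooth partition of unity on $[t_1,t_*)$, with $[\zeta_k]\le C$ and $\zeta_k$ supported in $[t_k-T_k/2,t_{k+1}+T_k/2]$. The error $\mathcal E=\Delta u_0-f_0\Delta|u_0|$ is supported in $t\ge t_1$, and $\|\zeta_k\mathcal E\|_{k,*}$ is negligible in terms of $N_k$.

\begin{lem}\label{local}
There is an absolute constant $C_0\ge1$ with the following property. Let $F$ be real and supported in $\operatorname{supp}\zeta_k\cap\{t\ge t_1\}$. There are $v_k$, $\gamma_k$, $R_k$, real and linear in $F$, with $\gamma_k$ smooth and
$$\Delta v_k=F+\gamma_k\Delta|u_0|+R_k .$$
They are supported in $t\ge t_1$ and within four periods of $t_k$, except that $v_1$ and $v_2$ may extend to $t=-\infty$. Moreover:
\begin{enumerate}
\item $\|v_k\|_{k,J}\le CN_kT_k\|F\|_{k,*}$ for each forced interval $J$;
\item $\|v_k\|_{k,J}+[\gamma_k]\le N_k^{C_0}\|F\|_{k,*}$ for each interval $J$ of length at most $10T_k$;
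\item $\|R_k\|_{k,*}$ is a negligible multiple of $\|F\|_{k,*}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $N=N_k$ and $T=T_k$, and first let $k\ge3$. Choose control times $t_+\in\{t_{k+2},t_{k+3}\}$ and $t_-\in\{t_{k-2},t_{k-1}\}$ with $t_->t_1$. Near these times $u_0$ is a two-mode function as in Lemma \ref{control}. The band of frequencies in that lemma contains the band $||\xi|-N|<B$.

So we can find $\gamma_+$, supported near $t_+$, such that $\gamma_+\Delta|u_0|$ has moments $-m_\xi(F)$ for $N\le|\xi|<N+B$ and $0$ for $N-B<|\xi|<N$. Likewise we can find $\gamma_-$, supported near $t_-$, such that $\gamma_-\Delta|u_0|$ has moments $0$ in the first range and $-m_\xi(F)$ in the second.

To estimate $\gamma_\pm$, put the origin of time at $t_\pm$. For the moments to be cancelled there, $(|\xi|-N)t\le0$ on the support of $F$. Hence \eqref{moment} and Lemma \ref{control} give $[\gamma_\pm]\le N^C\|F\|_{k,*}$.

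Put $\gamma_k=\gamma_++\gamma_-$ and $v=G(F+\gamma_k\Delta|u_0|)$. All moments of the source with $||\xi|-N|<B$ vanish. By Lemma \ref{green}, $v$ is negligible at distance at least $T/8$ from $[t_-,t_+]$. Let $v_k$ be $v$, cut off at distances between $T/8$ and $T/4$ from that interval, and let $R_k$ be the commutator term. This gives (3), and (2) follows from Lemma \ref{green}(1).

The function $v_k$ vanishes on the forced intervals outside $[t_-,t_+]$. On those inside, $G(\gamma_+\Delta|u_0|)$ is negligible by Lemma \ref{green}(2), and $G(\gamma_-\Delta|u_0|)$ is negligible by Lemma \ref{green}(3). Thus (1) follows from Lemma \ref{green}(1) applied to $F$ alone.

For $k=1,2$ omit $\gamma_-$ and the cutoff on the left. The bound (2) for intervals to the left of $t_1$ follows from Lemma \ref{green} and \eqref{moment}.
\end{proof}

Let $p=2C_0+2$. Consider the Banach space of real distributions on $\{t<t_*\}$, supported in $t\ge t_1$, with norm
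$$|||F|||=\sup_kN_k^p\|\zeta_kF\|_{k,*}.$$
Apply Lemma \ref{local} to each $\zeta_kF$ and sum. This defines linear maps $v(F)$, $\gamma(F)$, $R(F)$ with $\Delta v=F+\gamma\Delta|u_0|+R$. The pair $u=u_0+v$, $f=f_0+\gamma$ solves \eqref{eq} in $\{t<t_*\}$ exactly when
$$F=\Psi(F):=-\mathcal E-R(F)+(f_0+\gamma(F))\,\Delta\big(|u_0+v(F)|-|u_0|\big).$$

We estimate the Lipschitz constant of $\Psi$ on the unit ball, using \eqref{mult} and $||a|-|a'||\le|a-a'|$. The function $f_0$ is supported in the forced intervals, where $[f_0]\le C\delta/(N_kT_k)$. By Lemma \ref{local}(1), its term contributes at most $C\delta$. By Lemma \ref{local}(2), the term with $\gamma$ contributes at most $Cn_1^{2C_0-p}$. The contribution of $R$ and the norm $|||\mathcal E|||$ tend to $0$ as $n_1\to\infty$.

Fix $\delta$ small, and then $n_1$ large. Then $\Psi$ is a contraction of the unit ball, and we obtain a solution $(u,f)$ of \eqref{eq}. The function $f$ is smooth in $\{t<t_*\}$ and vanishes for $t\le t_1$. For $J=[t_k,t_{k+1}]$,
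\begin{equation}\label{final}
|f|+N_k^{-1}|\nabla f|\le CN_k^{-1/2}\log N_k\ \text{ in }J,\qquad\|u-u_0\|_{k,J}\le CN_k^{-3}.
\end{equation}
The second bound also holds, with $k=1$, on each interval of length $T_1$ to the left of $t_1$.

\subsection{Proof of Theorem \ref{example}}
Lift $u$ and $f$ to $\R^3$ and extend them by zero to $t\ge t_*$. Let $u^\pm=\max(\pm u,0)$, $\Omega^\pm=\{\pm u>0\}$ and $h=(1-f)/(1+f)$.

\medskip\noindent{\bf The modulus of $h$.}
We have $|f|\le1/2$. The function $f$ is a sum of pieces with bounded overlap, each satisfying the first bound in \eqref{final} for some $k$. Use the gradient bound at distances $r\le1/N_k$ and the sup bound at larger distances. Each piece then has modulus of continuity $Cr^{1/2}\log(1/r)$ for small $r$. Hence so do $f$ and $\log h$.

\medskip\noindent{\bf The free boundary problem.}
In $\{t<t_*\}$ the function $w=u-f|u|$ satisfies
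$$\Delta w=-2\operatorname{div}(|u|\nabla f)+|u|\Delta f,\qquad|u|\le2|w| .$$
Starting from $u\in L^2_{\rm loc}$, we get $w\in W^{1,2}_{\rm loc}$ and then $w\in W^{1,6}_{\rm loc}$. So $w$ and $u$ are continuous. By \eqref{eq}, $u$ is harmonic where it is nonzero. Thus $u^\pm$ are subharmonic and $\Delta u^-=h\Delta u^+$ in $\{t<t_*\}$.

By subharmonicity and \eqref{final}, $|u|\le N_k^Ca_k$ in the $k$th period. For $k\geq2$ we have $a_k\le2e^{-N_{k-1}T_{k-1}}$, which is negligible, while $t_*-t\ge1/N_k$ in that period. Therefore $|u|\le C_m|t-t_*|^m$ near the plane $\{t=t_*\}$, for every $m$. It follows that $u^\pm$ are continuous and subharmonic in $\R^3$, and that $\omega^\pm=\Delta u^\pm$ give no mass to the plane. So $\omega^-=h\omega^+$ in $\R^3$. By Corollary \ref{continuity}, which uses only \eqref{problem}, $\partial\Omega^+=\partial\Omega^-$.

\medskip\noindent{\bf The singular plane.}
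Consider a ball of radius $10/N_k$ centered on $\{t=t_k\}$. In it $u_0=W_k$, and each of the sets $\{\pm W_k\ge ca_k\}$ has measure at least $cN_k^{-3}$. By \eqref{final}, $u$ takes both signs in the ball. Hence the plane $\{t=t_*\}$ lies in the boundary, and each of its points is a limit of boundary points off the plane. By invariance of domain, the boundary is not a topological hypersurface near any of these points.

\medskip\noindent{\bf Connectedness.}
For $t<t_1$ the function $v=u-W_1$ is harmonic. By \eqref{final} and interior estimates,
$$|v|+n_1^{-1}|\nabla v|\le Cn_1^{-1}e^{-n_1(t-t_1)},\qquad t\le t_1-T_1 .$$
Recall that
$$W_1=\cos\theta_1\,e^{-n_1(t-t_1)}\cos n_1x+\sin\theta_1\,e^{-n_2(t-t_1)}\cos n_2y,\qquad\theta_1=\frac\pi{2L}\le\frac\pi{10}.$$
Choose $t_0<t_1-T_1$ such that the second amplitude is at least ten times the first for $t\le t_0$. For such $t$ and fixed $x$, $u$ changes sign exactly once between consecutive extrema of $\cos n_2y$. So each point of $\Omega^+\cap\{t\le t_0\}$ is joined in $\Omega^+$ to one of the half-planes $\{y=2\pi l/n_2,\ t\le t_0\}$, $l\in\mathbb Z$, and these lie in $\Omega^+$.

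Also $u>0$ on the half-lines $\{x=0,\ y=2\pi l/n_2,\ t\le t_1-T_1\}$, where both terms of $W_1$ are positive. Likewise $u>0$ on the line $\{x=0,\ t=t_1-T_1\}$, where the first term dominates. These lines join all the half-planes.

Finally, every component of $\Omega^+$ meets $\{t\le t_0\}$, by the maximum principle for bounded subharmonic functions in the slab $\{t_0<t<t_*\}$. Thus $\Omega^+$ is connected. The translation by $(\pi/n_1,\pi/n_2,0)$ changes the sign of $W_1$, so the same argument applies to $\Omega^-$. \qed

\end{document}
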